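\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\isomtr}[1]{\langle #1\rangle_{\equiv}}
\newcommand{\isomrf}[1]{\langle #1\rangle_{\simeq}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
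\newcommand{\UU}{\mathcal{U}}
\newcommand{\Amb}{\mathfrak{A}}
\newcommand{\Dtwo}{D_2(\boldsymbol{\Sigma}^0_2)}

\begin{document}

\title[The simplest isometry and isomorphism classes]{The simplest isometry and isomorphism classes of Banach spaces.\\ A counterexample to a conjecture of Johnson, Lindenstrauss and Schechtman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
C\'uth, Dole\v{z}al, Doucha and Kurka proved that, among separable infinite-dimensional Banach spaces, only $\ell_2$ has a closed isometry class and only $\ell_2$ has an $F_\sigma$ isomorphism class. We find the optimal form of both statements.

We prove that a space with an $F_\sigma$ isometry class is isometric to $\ell_2$, and that a space whose isomorphism class is the union of an $F_\sigma$-set and a $G_\delta$-set is isomorphic to $\ell_2$. In particular, no isomorphism class is $G_\delta$. Then we construct a space, not isomorphic to $\ell_2$, whose isomorphism class is the intersection of an $F_\sigma$-set and a $G_\delta$-set.

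This space is determined up to isomorphism by its finite-dimensional subspaces, which disproves a conjecture of Johnson, Lindenstrauss and Schechtman from 1996.
\end{abstract}
\maketitle

\section*{Introduction}

Since the work of Bossard \cite{Bo02}, descriptive set theory has been used to measure how hard it is to define a given class of separable Banach spaces. To speak of exact Borel classes one needs a topology on the set of codes. Such topologies were introduced by Godefroy and Saint-Raymond \cite{GS18} and by C\'uth, Dole\v{z}al, Doucha and Kurka \cite{CDDK1}. We use the Polish spaces $\PP_\infty$ and $\BB$ of the latter paper. All spaces in the three theorems below are real, separable and infinite-dimensional, and the statements hold in both codings.

The first main theorem of \cite{CDDK2} says that $\ell_2$ is the only space with a closed isometry class and, up to isomorphism, the only space with an $F_\sigma$ isomorphism class. Later work described the spaces with $G_\delta$ isometry classes \cite{CDR} and computed the complexity of the isometry classes of $C(K)$ for countable $K$ \cite{CDKR}. To our knowledge, the two characterizations of $\ell_2$ have not been improved. Our aim is to decide exactly how far they extend.

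\begin{thmx}\label{thm:A}
\begin{enumerate}
\item If the isometry class of $X$ is an $F_\sigma$-set, then $X$ is isometric to $\ell_2$ (see Theorem~\ref{thm:isometry}).
\item If the isomorphism class of $X$ is the union of an $F_\sigma$-set and a $G_\delta$-set, then $X$ is isomorphic to $\ell_2$. No isomorphism class is a $G_\delta$-set (see Theorem~\ref{thm:isomorphism}).
\end{enumerate}
\end{thmx}

The last assertion was known except for the class of the Gurari\u{\i} space, and it answers the first part of \cite[Question 2]{CDDK2}. Part (1) is optimal, since the isometry class of $L_p[0,1]$ is $G_\delta$ for $1\le p<\infty$ by \cite{CDDK2}.

One might expect that (2) is far from optimal. The lowest previous bound we know for a non-Hilbertian isomorphism class is $G_{\delta\sigma}$, obtained in \cite{CDDK2} for the spaces determined by their pavings. This suggests that $\ell_2$ could be the only space whose class is both $F_{\sigma\delta}$ and $G_{\delta\sigma}$. However, the characterization already fails for the class $\Dtwo$ of intersections of an $F_\sigma$-set and a $G_\delta$-set.

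\begin{thmx}\label{thm:B}
Every Borel isomorphism class other than that of $\ell_2$ is $\Dtwo$-hard (see Theorem~\ref{thm:isomorphism}). There is a space, not isomorphic to $\ell_2$, whose isomorphism class is $\Dtwo$-complete (see Theorem~\ref{thm:example}).
\end{thmx}

The example also settles a problem which has nothing to do with codings. A separable space $X$ is \emph{determined by its finite-dimensional subspaces} if it is isomorphic to every separable $Y$ such that each of $X$, $Y$ is crudely finitely representable in the other. Johnson, Lindenstrauss and Schechtman showed that such a space has to be close to $\ell_2$. They found non-Hilbertian spaces which are determined by their pavings, and they conjectured that in infinite dimension only $\ell_2$ is determined by its finite-dimensional subspaces \cite[Conjecture 7.3]{JLS96}. Question 1 of \cite{CDDK2} is an equivalent form of this conjecture.

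\begin{thmx}\label{thm:C}
There is a superreflexive space which is determined by its finite-dimensional subspaces and is not isomorphic to $\ell_2$ (see Theorem~\ref{thm:example}).
\end{thmx}

Let us indicate how the construction works and where its ingredients come from. We place a given finite-dimensional space $F$ in a larger one, $U$, which has so few operators that any isomorphic copy of $U$ in our ambient space contains an almost isometric, well complemented copy of $F$. The use of randomness to eliminate operators goes back to Gluskin \cite{Gl81} and Szarek \cite{Sz83}. We iterate this step, each time perturbing the previous space only in very high dimensions. Lacunary constructions near Hilbert space appear in \cite{J80,JLS96}, and Johnson and Szankowski \cite{JS12} used slow growth of Euclidean distortion to find a non-Hilbertian space containing a complemented copy of each of its subspaces. Finally, we prove an absorption result modelled on Arveson's proof \cite{Ar77} of Voiculescu's theorem, and conclude in the manner of Pe\l czy\'nski's decomposition method.

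\section{Preliminaries}

In this section we fix the notation and collect the known results that we use.

\subsection{Notation}
Banach spaces are real and subspaces are closed. We write $X\equiv Y$ for linear isometry, $X\simeq Y$ for isomorphism and $d_{BM}$ for the Banach--Mazur distance. The \emph{distortion} of an embedding $T$ is $\|T\|\|T^{-1}\|$. We say that $Y$ is \emph{$K$-representable} in $X$ if, for every $\varepsilon>0$, every finite-dimensional subspace of $Y$ embeds into $X$ with distortion less than $K+\varepsilon$. If this holds for some $K$, then $Y$ is \emph{crudely finitely representable} in $X$.

For hard and complete sets see \cite[Definition 22.9]{Ke}. The next lemma is a standard application of category quantifiers.

\begin{lemma}\label{lem:hard}
Let $A$ be a Borel subset of a Polish space $P$ which is not the union of an $F_\sigma$-set and a $G_\delta$-set. Then $A$ is $\Dtwo$-hard.
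\end{lemma}
\begin{proof}
Let $\varphi\colon\Nat^\Nat\to P$ be a continuous open surjection \cite[7.14]{Ke}. For $F\subseteq\Nat^\Nat$ let $F^\triangle$ be the set of $p\in P$ such that $F$ is non-meager in $\varphi^{-1}(p)$. If $F$ is closed, then $F^\triangle$ is the union of the sets $\varphi(O)\setminus\varphi(O\setminus F)$ over basic open $O$. Hence $F^\triangle$ is $F_\sigma$ whenever $F$ is. If $\varphi^{-1}(A)=F_1\cup(\Nat^\Nat\setminus F_2)$ with $F_\sigma$-sets $F_1,F_2$, then $A=F_1^\triangle\cup(P\setminus F_2^\triangle)$, which is excluded. So $\varphi^{-1}(A)$ does not reduce to the complement of any $\Dtwo$-set. By Wadge's lemma \cite[21.14]{Ke}, every $\Dtwo$-set in a zero-dimensional Polish space reduces to $\varphi^{-1}(A)$, and hence to $A$.
\end{proof}

\subsection{Notions and results from \cite{CDDK1}}
Let $V$ be the rational vector space with basis $(e_i)_{i\in\Nat}$. A pseudonorm $\mu$ on $V$ extends to $c_{00}$, and $X_\mu$ denotes the completion of the associated normed space. The set $\PP_\infty\subseteq\Rea^V$ consists of the pseudonorms with $\dim X_\mu=\infty$, and $\BB\subseteq\PP_\infty$ consists of those which are norms on $c_{00}$. Both are Polish in the pointwise topology. The sets of $\mu$ with $X_\mu\equiv X$ and with $X_\mu\simeq X$ are denoted by $\isomtr{X}$ and $\isomrf{X}$. It suffices to prove lower bounds in $\BB$ and upper bounds in $\PP_\infty$.

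For a sequence $x=(x_i)$ in a Banach space put $\mu_x(\sum a_ie_i)=\|\sum a_ix_i\|$. The map $x\mapsto\mu_x$ is continuous, and $\mu_x\in\BB$ if and only if $x$ is linearly independent.

\begin{lemma}\label{lem:LM}
Let $X$ be separable and $K\ge1$. In $\PP_\infty$, the set $L_K$ of those $\mu$ for which $X_\mu$ is $K$-representable in $X$ is closed, and the set $M_K$ of those $\mu$ for which $X$ is $K$-representable in $X_\mu$ is $G_\delta$.
\end{lemma}
\begin{proof}
By \cite[Lemma 2.4]{CDDK1}, a finite tuple from $V$ is linearly independent in $X_\mu$ for an open set of $\mu$, and on this set its span depends $d_{BM}$-continuously on $\mu$. Now $\mu\notin L_K$ if and only if some such span $E$ satisfies $\inf_{F\subseteq X}d_{BM}(E,F)>K$. Next, let $X_1\subseteq X_2\subseteq\dots$ be finite-dimensional with union dense in $X$. Then $\mu\in M_K$ if and only if for every $n$ some such span $E$ satisfies $d_{BM}(E,X_n)<K+1/n$.
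\end{proof}

\subsection{Ultraproducts and concentration}
We fix a free ultrafilter $\UU$ on $\Nat$ and write $(Z_i)_\UU$ for ultraproducts and $X_\UU\supseteq X$ for ultrapowers; see \cite{He80}. If $(Z_i)_\UU$ is reflexive, then its dual is $(Z_i^*)_\UU$, because the latter is a closed norming subspace of the dual. In that case every finite rank operator on $(Z_i)_\UU$ is induced by a bounded sequence of finite rank operators on the spaces $Z_i$.

\begin{lemma}\label{lem:dvoretzky}
Let $E$ be a finite-dimensional subspace of an infinite-dimensional space $X$. There is $H\subseteq X_\UU$ with $H\equiv\ell_2$ such that, for $e\in E$ and $h\in H$, the norm $\|e+h\|$ depends only on $e$ and $\|h\|$. In particular, $\|e+h\|\ge\max\{\|e\|,\|h\|\}$.
\end{lemma}
\begin{proof}
Milman's form of Dvoretzky's theorem (see \cite{MS86}) gives, for any $m$ and finitely many Lipschitz functions on $S_X$, a subspace $H_m\subseteq X$ with $d_{BM}(H_m,\ell_2^m)<1+1/m$ on whose sphere each of the functions oscillates by less than $1/m$. Apply it to the functions $h\mapsto\|e+h\|$, where $e$ runs over the first $m$ terms of a dense sequence in $E$, and take $H\subseteq(H_m)_\UU$. The last assertion follows from $\|e+h\|=\|e-h\|$.
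\end{proof}

We also use two classical inequalities. \emph{Grothendieck's inequality} says that if $|\sum m_{ij}s_it_j|\le1$ for all signs $s_i,t_j$, then $|\sum m_{ij}\langle x_i,y_j\rangle|\le K_G$ for all $x_i,y_j$ in the unit ball of a Hilbert space, with an absolute constant $K_G$. The second one is \cite[Theorem 5.17]{Me19}: if $\beta$ is an $L$-Lipschitz function on a finite power of $SO(N)$, equipped with the Haar probability and the $\ell_2$-sum of the Hilbert--Schmidt metrics, then
\begin{equation}\label{eq:conc}
\mathbb P(|\beta-\Ex\beta|\ge u)\le2\exp\big(-(N-2)u^2/(24L^2)\big),\qquad u>0.
\end{equation}

\section{Borel classes which characterize the Hilbert space}

This section is devoted to Theorem~\ref{thm:A}. Both parts rest on the following variant of the diagonal argument used in \cite{CDDK2} for $F_\sigma$ isomorphism classes.

\begin{lemma}\label{lem:baire}
Let $W=E\oplus W'$ be separable and infinite-dimensional, where $E$ has a basis $x_1,\dots,x_m$, $m\ge0$. Let $\DD$ be the set of linearly independent sequences which continue this basis by vectors from $W'$ and span a dense subspace of $W$. Suppose that an $F_\sigma$-set $\FF\subseteq\BB$ contains $\mu_x$ for all $x\in\DD$.

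Then there are $n>m$ and a nonempty open set $O\subseteq(W')^{n-m}$ such that every separable infinite-dimensional $Y\subseteq W_\UU$ containing $E$ and a tuple from $O$ is isometric to $X_\mu$ for some $\mu\in\FF$.
\end{lemma}
\begin{proof}
We regard $\DD$ as a dense $G_\delta$-subset of $(W')^\Nat$. By the Baire theorem there are a closed subset $\FF_0$ of $\BB$ contained in $\FF$, a number $n$ and a nonempty open set $O$ such that $\mu_x\in\FF_0$ whenever $x\in\DD$ and $(x_{m+1},\dots,x_n)\in O$. We may assume that $O$ consists of linearly independent tuples.

Given $Y$, we have $Y=E\oplus(Y\cap W'_\UU)$. So $Y$ is the closed span of a linearly independent sequence $y$ which starts with $x_1,\dots,x_m$ and a tuple from $O$, and continues in $W'_\UU$. Passing to representatives, we see that $\mu_y$ lies in the closure of the set of $\mu_x$, where $x$ has the same first $n$ terms and continues in $W'$. Since $\DD$ is dense and $O$ is open, $\mu_y\in\FF_0$.
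\end{proof}

\subsection{Spaces with \texorpdfstring{$F_\sigma$}{F-sigma} isometry classes}

\begin{theorem}\label{thm:isometry}
Let $X$ be separable and infinite-dimensional. If $\isomtr{X}$ is an $F_\sigma$-set in $\BB$, then $X\equiv\ell_2$.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:baire} with $m=0$ gives $x_1,\dots,x_n\in X$ and $\varepsilon>0$ with the following property: a separable infinite-dimensional subspace of $X_\UU$ is isometric to $X$ as soon as it contains vectors $x_i'\in X$ with $\|x_i'-x_i\|\le\varepsilon\|x_i\|$, $i\le n$. Thus $X\equiv E\oplus H$, where $E=\Span\{x_1,\dots,x_n\}$ and $H$ comes from Lemma~\ref{lem:dvoretzky}. Write $\|e+h\|=N(e,\|h\|)$, so that
\[
\max\{\|e\|,t\}\le N(e,t)\le\|e\|+t.
\]
Fix a Euclidean norm $|\cdot|\le\varepsilon\|\cdot\|$ on $E$. For $j\ge0$ let $Y_j$ be $E\oplus H$ with the norm
\[
e+h\mapsto N\big(e,\sqrt{j|e|^2+\|h\|^2}\big).
\]
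For any linear isometry $T\colon(E,|\cdot|)\to H$, the subspace
\[
Y_T=\{e+Te+h\colon e\in E,\ h\in H,\ h\perp T(E)\}
\]
of $Y_j$ is isometric to $Y_{j+1}$. This also shows, by induction, that the formula defines a norm.

We have $Y_0\equiv X$. Suppose that $Y_j\equiv X$, and let $u_i+h_i$, with $u_i\in E$ and $h_i\in H$, correspond to $x_i$ under a surjective isometry. Choose $T$ with range orthogonal to $h_1,\dots,h_n$. Then $Y_T$ contains $u_i+Tu_i+h_i$, and the norm of $Tu_i$ in $Y_j$ is $|u_i|\le\varepsilon\|u_i\|\le\varepsilon\|x_i\|$. Hence $Y_{j+1}\equiv Y_T\equiv X$.

The bounds on $N$ give $d_{BM}(Y_j,\ell_2)\to1$. So $d_{BM}(X,\ell_2)=1$, and $X$ satisfies the parallelogram law.
\end{proof}

\subsection{Unions of an \texorpdfstring{$F_\sigma$}{F-sigma}-set and a \texorpdfstring{$G_\delta$}{G-delta}-set}

\begin{theorem}\label{thm:isomorphism}
Let $X$ be separable and infinite-dimensional. Then $\isomrf{X}$ is not a $G_\delta$-set in $\BB$. If $X\not\simeq\ell_2$, then $\isomrf{X}$ is not the union of an $F_\sigma$-set and a $G_\delta$-set, and so it is $\Dtwo$-hard provided that it is Borel.
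\end{theorem}
\begin{proof}
Suppose that $\isomrf{X}=\FF\cup\bigcap_kO_k$, where $\FF$ is $F_\sigma$, the sets $O_k$ are open, and either $\FF=\emptyset$ or $X\not\simeq\ell_2$. Then no element of $\FF$ codes a space isomorphic to $\ell_2$.

Fix $p\in\{1,2\}$. Starting with $E_0=\{0\}$, we construct finite-dimensional spaces $E_k=E_{k-1}\oplus_pG_k$, $G_k\ne\{0\}$, with bases extending each other, such that $\mu_y\in O_k$ for every linearly independent sequence $y$, in any superspace of $E_k$, which starts with the basis of $E_k$.

Given $E_{k-1}$, take $W'\subseteq X$ of codimension $m=\dim E_{k-1}$. Then $W=E_{k-1}\oplus_pW'$ is isomorphic to $X$. By Lemma~\ref{lem:dvoretzky}, every finite subset of $W$ lies in a subspace of $W_\UU$ isomorphic to $\ell_2$. So the conclusion of Lemma~\ref{lem:baire} fails, and there is $x\in\DD$ with $\mu_x\notin\FF$. As $\mu_x\in\isomrf{X}$, we get $\mu_x\in O_k$. Since $O_k$ is open, $G_k=\Span\{x_{m+1},\dots,x_n\}$ works for large $n$.

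The union of the bases gives a code of $(\bigoplus_kG_k)_p$ lying in $\bigcap_kO_k$. Hence $X$ is non-reflexive (take $p=1$) and reflexive (take $p=2$), a contradiction. The statement on hardness follows from Lemma~\ref{lem:hard}.
\end{proof}

\section{Finite-dimensional spaces with few operators}

Here we construct the building blocks of our example. The outcome is Proposition~\ref{prop:rigid}.

\subsection{Tensor spaces}
We need finite-dimensional spaces which, like $\ell_q^d$, come with vector-valued versions.

\begin{definition}\label{def:tensor}
A \emph{tensor space} is a finite-dimensional vector space $E$ together with a norm on $E\otimes Z$ for every Banach space $Z$, such that the resulting spaces $E[Z]$ have the following properties.
\begin{enumerate}[(i)]
\item $\|I\otimes a\colon E[Z]\to E[Z']\|\le\|a\|$ for every operator $a\colon Z\to Z'$.
\item The canonical bijection $E[(Z_i)_\UU]\to(E[Z_i])_\UU$ is always an isometry.
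\end{enumerate}
We regard $E$ as the Banach space $E[\Rea]$.
\end{definition}

Applying (i) to operators from and to $\Rea$, we obtain
\[
\|e\otimes z\|=\|e\|\|z\|,\qquad\|(\phi\otimes I)x\|\le\|\phi\|\|x\|\quad(\phi\in E^*,\ x\in E[Z]).
\]
So $E[Z]$ is isomorphic to $Z^{\dim E}$ with constants independent of $Z$, and (ii) makes sense.

The space $\ell_q^d$ is a tensor space, $\ell_q^d[Z]$ being the $\ell_q$-sum of $d$ copies of $Z$. A subspace $U$ of a tensor space $E$ is a tensor space with the norms inherited from $E[Z]$. If $Q\colon E\to R$ is a linear surjection, then $R$ is a tensor space with the quotient norms given by $Q\otimes I$. Here (ii) holds because ultraproducts preserve metric quotient maps. Finally, if $E$ and $R$ are tensor spaces, so is $E[R]$, where $E[R][Z]=E[R[Z]]$. Subspaces, quotients and compositions always carry these structures.

\begin{proposition}\label{prop:rigid}
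Let $F\ne\{0\}$ be a tensor space, $1<q<2$ and $\theta>0$. There are a quotient $R$ of some $\ell_q^d$ and a subspace $U\subseteq F[R]$ with the following properties.
\begin{enumerate}[(a)]
\item $d_{BM}(U,\ell_2^{\dim U})\ge1/\theta$.
\item For every finite-dimensional Hilbert space $H$ and every $T\colon U\to U[H]$ with $\|T\|\le1$, there are $h\in H$ and a unit vector $r\in R$ such that $F\otimes r\subseteq U$ and
\[
\|T(f\otimes r)-f\otimes r\otimes h\|\le\theta\|f\|,\qquad f\in F.
\]
\end{enumerate}
\end{proposition}

\subsection{The random construction}
Fix $F$ and $q$. Put $\alpha=1/q-1/2$ and let $q'$ be the conjugate exponent. Let $f_1,\dots,f_n$ be a basis of $F$ and $f_0=f_1+\dots+f_n$. Let $N$ be a large even integer. In this subsection, the symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$, and the implied bounds depend only on $F$ and $q$. The letter $H$ stands for an arbitrary finite-dimensional Hilbert space.

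Let $R$ be a Euclidean space, with norm $|\cdot|$, which is the orthogonal sum of subspaces $D_*,D_0,\dots,D_n$ of dimension $N/2$. Put $\Lambda=\{0,\dots,n\}\times\{1,2\}$. For each $t=(s,i)\in\Lambda$ we shall choose an isometry $O_t\colon\ell_2^N\to(R,|\cdot|)$ with range $D_*\oplus D_s$. We make $R$ a quotient of $\ell_q^{|\Lambda|N}$ by means of the map $(y_t)_{t\in\Lambda}\mapsto\sum_tO_ty_t$, we write $\|\cdot\|$ for the quotient norms, and we put
\[
U=F\otimes D_*+\sum_{s=0}^nf_s\otimes D_s\subseteq F[R].
\]

We identify $N\times N$ matrices with entries in $H$ with operators $\Rea^N\to\Rea^N\otimes H$, and we abbreviate $O_t\otimes I$ to $O_t$. The trace of such a matrix is an element of $H$. For operators, $\langle\cdot,\cdot\rangle$ and $|\cdot|_2$ denote the Hilbert--Schmidt inner product and norm. A matrix is called
\begin{itemize}
\item \emph{admissible} if its columns lie in the unit ball of $\ell_q^N[H]$;
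\item \emph{simple} if it is admissible and has at most one nonzero entry in each column;
\item a \emph{matching} if it is simple and has at most one nonzero entry in each row.
\end{itemize}

\begin{lemma}\label{lem:haar}
The isometries $O_t$ can be chosen so that the following holds for all $H$, all $s$, all $t,t'\in\Lambda$, all matchings $C$ and all admissible $B$, where $a=(s,1)$ and $b=(s,2)$:
\begin{gather}
\langle O_tC,O_{t'}B\rangle=o(N)\quad\text{if }t\ne t',\label{eq:haar1}\\
\langle O_tCO_a^*,O_{t'}BO_b^*\rangle-\delta_{ta}\delta_{t'b}N^{-1}\langle\tr C,\tr B\rangle=o(N).\label{eq:haar2}
\end{gather}
\end{lemma}
\begin{proof}
Fix isometries $J_s$ of $\ell_2^N$ onto $D_*\oplus D_s$. For $t=(s,i)$ put $O_t=J_s\Omega_t$, where the $\Omega_t$ are independent and Haar distributed in $SO(N)$. Let $\beta(C,B)$ denote any one of the $O(1)$ expressions on the left-hand sides.

Suppose first that $H=\Rea$, that $B$ is simple, and that the entries of $B$ and $C$ belong to $\{0,\pm1\}$. We claim that $|\Ex\beta(C,B)|\le1$. As $N$ is even, $\Omega_t$ and $-\Omega_t$ have the same distribution. So the mean vanishes in \eqref{eq:haar1}, and also in \eqref{eq:haar2} unless $\{t,t'\}=\{a,b\}$. In the two remaining cases we use the formula $\Ex\,\Omega_{ij}\Omega_{kl}=\delta_{ik}\delta_{jl}/N$ for a Haar distributed $\Omega$. It shows that the mean of the first term in \eqref{eq:haar2} is $N^{-1}\tr C\tr B$ for $(t,t')=(a,b)$, and $N^{-1}\tr(CB)\in[-1,1]$ for $(t,t')=(b,a)$. This proves the claim.

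The random part of $\beta(C,B)$ is $\langle O_{t'}^*O_tC,B\rangle$ or $\langle O_{t'}^*O_tCO_a^*O_b,B\rangle$. Since $C$ is a contraction on $\ell_2^N$ and $|B|_2\le\sqrt N$, this is a $4\sqrt N$-Lipschitz function of $(\Omega_t)_t$. By \eqref{eq:conc}, the probability that $|\beta(C,B)|>2N^{3/4}$ is at most $2\exp(-cN^{3/2})$ for an absolute $c>0$. There are at most $(2N+1)^{2N}$ pairs $(C,B)$. So for large $N$ we can fix the $O_t$ in such a way that $|\beta(C,B)|\le2N^{3/4}$ for all these pairs and all $\beta$.

Now let $H$ be arbitrary and $B$ simple. Once the positions of the nonzero entries are fixed, $\beta(C,B)$ has the form $\sum m_{ij}\langle c_i,b_j\rangle$, where $c_i$ and $b_j$ are these entries and the $m_{ij}$ do not depend on $H$. By Grothendieck's inequality, $|\beta(C,B)|\le2K_GN^{3/4}$.

Finally, let $B$ be admissible and $p=\lceil N^{1/8}\rceil$. Remove the $p$ largest entries from each column. The remaining entries have norm at most $p^{-1/q}$. Hence $B$ is the sum of $p$ simple matrices and a matrix $B'$ with $|B'|_2^2\le p^{-(2-q)/q}N=p^{-2\alpha}N$. As $|\beta(C,B')|\le2|C|_2|B'|_2$, we get
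\[
|\beta(C,B)|\le2K_GpN^{3/4}+2p^{-\alpha}N=o(N).\qedhere
\]
\end{proof}

From now on the isometries $O_t$ are those of Lemma~\ref{lem:haar}.

\begin{lemma}\label{lem:scalar}
Let $L\colon(D_*\oplus D_s,\|\cdot\|)\to R[H]$ have norm at most one. There is $h\in H$ such that
\[
\Ex\|Lg-g\otimes h\|=o(N^{1/q})
\]
whenever $g$ is the standard Gaussian vector of a subspace of $D_*\oplus D_s$.
\end{lemma}
\begin{proof}
Put $a=(s,1)$ and $b=(s,2)$. The columns of $O_a$ and $O_b$ lie in the unit ball of $(R,\|\cdot\|)$. Lifting their images under $L$, we find admissible matrices $A_t$, $B_t$ with $LO_a=\sum_tO_tA_t$ and $LO_b=\sum_tO_tB_t$. Since $O_aO_a^*=O_bO_b^*$,
\[
\sum_{t'}O_{t'}A_{t'}O_a^*=\sum_{t'}O_{t'}B_{t'}O_b^*.
\]
Put $h=N^{-1}\tr B_b$ and $A_t'=A_t-\delta_{ta}I\otimes h$. Then $\|h\|\le1$, so the columns of $A_t'$ have norm at most $2$ in $\ell_q^N[H]$. Take the inner product of the last display with $O_tCO_a^*$. By Lemma~\ref{lem:haar}, there is a positive $\tau=o(1)$ such that
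\begin{equation}\label{eq:matching}
|\langle C,A_t'\rangle|\le\tau^2N\quad\text{for every $t$ and every matching }C.
\end{equation}

Fix $t$. Among the entries of $A_t'$ of norm at least $\tau$, choose a maximal family with no two members in the same row or column. Normalizing these entries gives a matching, so by \eqref{eq:matching} the family has at most $\tau N$ members. By maximality, all entries outside the corresponding rows and columns have norm less than $\tau$. Write $A_t'=A^{(1)}+A^{(2)}$, where $A^{(1)}$ consists of the chosen rows. Then
\[
|A^{(1)}|_2^2\le4N,\qquad|A^{(2)}|_2^2\le4\tau N+4\tau^{2-q}N=o(N).
\]
For a vector with $k$ nonzero coordinates, the $\ell_q$-norm is at most $k^\alpha$ times the $\ell_2$-norm. Also, $O_a^*g$ is the standard Gaussian vector of a subspace of $\ell_2^N$. Therefore
\[
\Ex\|A_t'O_a^*g\|_{\ell_q^N[H]}\le(\tau N)^\alpha|A^{(1)}|_2+N^\alpha|A^{(2)}|_2=o(N^{1/q}).
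\]
It remains to note that $Lg-g\otimes h=\sum_tO_tA_t'O_a^*g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
For $g\in R$ let $\|g\|_*$ be the norm of the functional $\langle\cdot,g\rangle$ on $(R,\|\cdot\|)$, so $\|g\|_*^{q'}=\sum_{t,i}|\langle O_te_i,g\rangle|^{q'}$. Let $g$ be the standard Gaussian vector of a subspace of $R$ of dimension at least $N/2$. Then $\Ex\|g\|_*^{q'}=O(N)$. Hence there is $c>0$, depending only on $F$ and $q$, such that for large $N$ we have with probability at least $1/2$
\begin{equation}\label{eq:flat}
|g|^2\ge N/4,\qquad\|g\|_*\le N^{1/q'}/(4c),\qquad\text{and so}\qquad\|g\|\ge cN^{1/q}.
\end{equation}

(a) The space $U$ contains $f_0\otimes(D_*\oplus D_0)$, an isometric copy of $(D_*\oplus D_0,\|\cdot\|)$. The standard Gaussian vector of $D_*\oplus D_0$ is a Gaussian sum of $N$ vectors from the unit ball, and its expected norm is at least $cN^{1/q}/2$. So the distance of $U$ to Euclidean space is at least $cN^\alpha/2$.

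(b) Let $\phi_1,\dots,\phi_n$ be biorthogonal to $f_1,\dots,f_n$. The operators $y\mapsto(\phi_i\otimes I)T(f_s\otimes y)$ from $D_*\oplus D_s$ to $R[H]$ have norm $O(1)$. By Lemma~\ref{lem:scalar} there are $h_{s,i}\in H$ such that
\begin{equation}\label{eq:approx}
\Big\|T(f_s\otimes g)-\sum_{i=1}^nf_i\otimes g\otimes h_{s,i}\Big\|=o(N^{1/q})
\end{equation}
holds in mean for the Gaussian vectors of $D_*$ and of $D_s$. By Markov's inequality we can fix $g_*\in D_*$ and $g_s\in D_s$, $0\le s\le n$, all satisfying \eqref{eq:flat}, such that \eqref{eq:approx} holds for every $s$ with $g=g_*$ and with $g=g_s$.

Applying the functional $\langle\cdot,g_s\rangle$ to the middle factor gives an operator $F[R[H]]\to F[H]$ of norm at most $\|g_s\|_*$. By the definition of $U$, it maps $U[H]$ into $f_s\otimes H$. So \eqref{eq:approx} for $g=g_s$ shows that the distance of $|g_s|^2\sum_if_i\otimes h_{s,i}$ from $f_s\otimes H$ is $o(N)$. Thus there is $h_s\in H$ with $\|\sum_if_i\otimes h_{s,i}-f_s\otimes h_s\|=o(1)$.

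Put $r=g_*/\|g_*\|$. Then $F\otimes r\subseteq U$, and \eqref{eq:approx} for $g=g_*$ gives
\[
\|T(f_s\otimes r)-f_s\otimes r\otimes h_s\|=o(1),\qquad0\le s\le n.
\]
Since $f_0=f_1+\dots+f_n$, it follows that $\|\sum_{i=1}^nf_i\otimes r\otimes(h_i-h_0)\|=o(1)$. So $\|h_i-h_0\|=o(1)$ for every $i$, and (b) holds with $h=h_0$ once $N$ is large.
\end{proof}

\section{A space determined by its finite-dimensional subspaces}

The goal of this section is the following result, which completes the proofs of Theorems~\ref{thm:B} and~\ref{thm:C}.

\begin{theorem}\label{thm:example}
There is a separable infinite-dimensional superreflexive space $X\not\simeq\ell_2$ which is determined by its finite-dimensional subspaces and such that $\isomrf{X}$ is $\Dtwo$-complete in both $\PP_\infty$ and $\BB$.
\end{theorem}

We first build a non-separable space $\Amb$. Then we show that all separable subspaces of $\Amb$ with sufficiently rich local structure are isomorphic to each other.

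\subsection{Spaces close to Hilbert space}
For a Banach space $Z$ let $\kappa(Z)$ be the logarithm of its Jordan--von Neumann constant, that is, the least $\kappa\ge0$ such that
\[
\|x+y\|^2+\|x-y\|^2\le2e^\kappa(\|x\|^2+\|y\|^2),\qquad x,y\in Z.
\]
An upper bound on $\kappa$ passes to subspaces, quotients, $\ell_2$-sums and ultraproducts. If $\kappa(Z_i)\to0$, then $(Z_i)_\UU$ is a Hilbert space. Moreover, for $1<q<2$ and $\alpha=1/q-1/2$,
\begin{equation}\label{eq:kappa}
\kappa(\ell_q^d[Z])\le\kappa(Z)+3\alpha.
\end{equation}
Indeed, let $\lambda$ be the norm of $(x,y)\mapsto(x+y,x-y)$ on $\ell_2^2[Z]$. Its norm on $\ell_q^2[Z]$, and hence on $\ell_q^2[\ell_q^d[Z]]$, is at most $2^\alpha\lambda$. So its norm on $\ell_2^2[\ell_q^d[Z]]$ is at most $2^{2\alpha}\lambda$, and $4\log2<3$.

For a tensor space $E$ and $x\in E[Z]$, let $\Gamma(x)$ be the function
\[
\Gamma(x)(\phi)=\|(\phi\otimes I)x\|^2,\qquad\phi\in B_{E^*}.
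\]
We compare such functions in the supremum norm. For $x,y\in E[Z]$,
\begin{equation}\label{eq:lip}
\|\Gamma(x)-\Gamma(y)\|_\infty\le\|x-y\|(\|x\|+\|y\|).
\end{equation}

\begin{lemma}\label{lem:near}
Let $E\ne\{0\}$ be a tensor space, $k\in\Nat$ and $m=(k+\dim E)\dim E$. There are $\eta\in(0,\frac12)$, $\delta>0$ and a finite family $\GG$ of subspaces of $E[\ell_2^m]$, containing the whole space, such that the following holds whenever $\kappa(Z)\le\delta$.
\begin{enumerate}[(a)]
\item If $x,y\in E[Z]$ and $\|\Gamma(x)-\Gamma(y)\|_\infty\le50\eta\max\{\|x\|,\|y\|\}^2$, then $\|x\|\le e^{1/k}\|y\|$.
\item If $\pi$ is a contractive projection on $Z$, $P=I\otimes\pi$ and $x\in E[Z]$, then $\|\Gamma(x)-\Gamma(Px)-\Gamma(x-Px)\|_\infty\le\eta\|x\|^2$.
\item If $Z'\subseteq Z$ and $\dim Z'\le m$, then there are $a\colon\ell_2^m\to Z$ and $b\colon Z\to\ell_2^m$ of norm at most $1+\eta/20$ such that $ab$ is the identity on $Z'$.
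\item If $F\subseteq E[Z]$ and $\dim F\le k$, then there are $G\in\GG$ and a linear bijection $u\colon F\to G$ such that $\|u\|\le2$ and $\|\Gamma(uf)-\Gamma(f)\|_\infty\le\eta\|f\|^2$ for $f\in F$.
\item If $F\subseteq W\subseteq E[Z]$ and $\dim F\le k$, then there are operators $C,S$ on $W$ such that $I-C$ and $S$ have finite rank, $\|C|_F\|\le\frac12$, and for $v,w\in B_W$
\[
\|\Gamma(Cv-Sw)+\Gamma(Sv+Cw)-\Gamma(v)-\Gamma(w)\|_\infty\le\eta.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We choose $\eta$ in (a), and then show that each of the other statements holds for small $\delta$. Except in (d), we argue by contradiction. So we have counterexamples with $\kappa(Z_i)\to0$, and $H=(Z_i)_\UU$ is a Hilbert space with $(E[Z_i])_\UU=E[H]$.

(a) If no pair $(\eta,\delta)$ works, we obtain $x,y\in E[H]$ with $\|x\|=1$, $\|y\|\le e^{-1/k}$ and $\Gamma(x)=\Gamma(y)$. The map $(\phi\otimes I)y\mapsto(\phi\otimes I)x$ is then a well-defined isometry between subspaces of $H$. It extends to a contraction $a$ on $H$ with $x=(I\otimes a)y$, which contradicts Definition~\ref{def:tensor}(i).

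(b) The projections induce a contractive, hence orthogonal, projection on $H$. For this projection the left-hand side vanishes.

(c) The subspaces $Z_i'$ give a subspace of $H$ of some dimension $j\le m$. Representatives of an orthonormal basis of this subspace and of the corresponding functionals on $H$ yield $a_i\colon\ell_2^j\to Z_i'$ and $b_i\colon Z_i\to\ell_2^j$. Along $\UU$ we have $\dim Z_i'=j$, $\lim\|a_i\|\le1$, $\lim\|b_i\|\le1$ and $b_ia_i\to I$. So $a_i$ and $(b_ia_i)^{-1}b_i$, padded by zeros, work for $\UU$-most $i$.

(d) By compactness, choose $\GG$ so that every subspace of $E[\ell_2^m]$ is mapped onto a member of $\GG$ by an operator within $\eta/20$ of the inclusion. We have $F\subseteq E\otimes Z'$ for some $Z'$ of dimension at most $k\dim E$. Take $b$ from (c), and let $u$ be $(I\otimes b)|_F$ followed by such an operator. On $Z'$, the map $b$ changes norms by a factor of at most $1+\eta/20$. Together with \eqref{eq:lip}, this shows that each of the two steps changes $\Gamma(f)$ by at most $\eta\|f\|^2/2$.

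(e) Put $W=(W_i)_\UU\subseteq E[H]$ and $F=(F_i)_\UU$. The space $W$ is reflexive, so its finite rank operators come from finite rank operators on the spaces $W_i$. It therefore suffices to find $C,S$ on $W$ with $C|_F=0$ and with $\eta/2$ in place of $\eta$. Their representatives then work for $\UU$-most $i$, since vectors violating the estimates would give vectors in $W$ violating the stronger ones.

Give $W$ the inner product inherited from $H^{\dim E}$. It defines an equivalent norm, to which the operator norms below refer. We have $\Gamma(w)(\phi)=\langle A_\phi w,w\rangle$, where $\{A_\phi\colon\phi\in B_{E^*}\}$ is a bounded family of self-adjoint operators on $W$ with finite-dimensional span. Put $Y_0=F$ and $Y_{j+1}=Y_j+\sum_\phi A_\phi Y_j$. Let $P_j$ be the orthogonal projection onto the finite-dimensional space $Y_j$, let $P_{-1}=0$, and put $B=\frac1L\sum_{j=0}^{L-1}P_j$ for a large integer $L$. The operators
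\[
(I-P_j)A_\phi P_j=(P_{j+1}-P_j)A_\phi(P_j-P_{j-1}),\qquad j\ge0,
\]
have orthogonal supports and orthogonal ranges. The commutator $[A_\phi,P_j]$ is the difference of this operator and its adjoint. Hence $\|[A_\phi,B]\|\le2\|A_\phi\|/L$.

Put $C=\cos(\frac\pi2B)$ and $S=\sin(\frac\pi2B)$. Then $I-C$ and $S$ have finite rank, and $C|_F=0$ because $B$ is the identity on $F$. The operator
\[
\begin{pmatrix}C&-S\\S&C\end{pmatrix}=\exp\left(\frac\pi2\begin{pmatrix}0&-B\\B&0\end{pmatrix}\right)
\]
on $W\oplus_2W$ is orthogonal, and its commutator with $A_\phi\oplus A_\phi$ has norm at most $\frac\pi2\|[A_\phi,B]\|\le\pi\|A_\phi\|/L$. For large $L$ this gives the required estimate.
\end{proof}

\subsection{The ambient space}
We define tensor spaces $E_k$ recursively, starting with $E_1=\Rea$, $E_1[Z]=Z$. Given $E_k$, let $m_k,\eta_k,\delta_k,\GG_k$ be provided by Lemma~\ref{lem:near} for $E_k$ and $k$. We may assume that $\delta_1\le1/2$ and $\delta_k\le\delta_{k-1}/2$.

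Put $d_k=m_k|\GG_k|$ and divide the coordinates of $\ell_2^{d_k}$ into blocks of length $m_k$, one for each $G\in\GG_k$. We place each $G$ on its own block, which does not change its norm, and put
\[
F_k=\bigoplus_{G\in\GG_k}G\subseteq E_k[\ell_2^{d_k}].
\]
Choose $q_k\in(1,2)$ with $3(1/q_k-1/2)\le\delta_k/2$. Apply Proposition~\ref{prop:rigid} to $F_k$, $q_k$ and $\theta=\eta_k/(8k)$, and call the resulting spaces $R_k$ and $E_{k+1}$. With $\Psi_k=\ell_2^{d_k}[R_k]$ we have inclusions of tensor spaces
\[
E_{k+1}\subseteq F_k[R_k]\subseteq E_k[\Psi_k],
\]
and $\kappa(\Psi_k[Z])\le\kappa(Z)+\delta_k/2$ by \eqref{eq:kappa}. The distance of $E_k$ to Euclidean space tends to infinity.

Taking ultraproducts over the index $l$, we define
\[
\Amb=(E_l[\ell_2])_\UU,\qquad Z_k=\big(\Psi_k[\Psi_{k+1}[\cdots\Psi_{l-1}[\ell_2]\cdots]]\big)_\UU.
\]
Then $\kappa(Z_k)\le\sum_{j\ge k}\delta_j/2\le\delta_k$, so Lemma~\ref{lem:near} applies to $E_k[Z_k]$. By Definition~\ref{def:tensor}(ii), we have $Z_k=\Psi_k[Z_{k+1}]$ and compatible isometric inclusions
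\begin{equation}\label{eq:chain}
\Amb\subseteq E_{k+1}[Z_{k+1}]\subseteq F_k[R_k[Z_{k+1}]]\subseteq E_k[Z_k].
\end{equation}
We write $\Gamma_k$ for the function $\Gamma$ associated with $E_k$. Since $\Amb\subseteq Z_1$ and $\kappa(Z_1)<\log2$, the space $\Amb$ is uniformly non-square. By James's theorem \cite{Ja64} it is superreflexive.

\begin{lemma}\label{lem:universal}
Each $E_k$ embeds isometrically into $\Amb$. A separable space which is $K$-representable in $\Amb$ embeds into $\Amb$ with distortion at most $K$.
\end{lemma}
\begin{proof}
We have $E_k[\ell_2^{m_k}]\in\GG_k$, and $F_k\otimes r\subseteq E_{k+1}$ for some unit vector $r$. So there is a unit vector $\psi\in\Psi_k$ with $E_k\otimes\psi\subseteq E_{k+1}$. The map $z\mapsto\psi\otimes z$ from $\ell_2$ to $\Psi_k[\ell_2]$ is an isometry with a contractive left inverse. It therefore induces an isometric embedding of $E_k[\ell_2]$ into $E_{k+1}[\ell_2]$. This gives the first assertion.

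Let $Y$ be separable and $K$-representable in $\Amb$, and let $Y_1\subseteq Y_2\subseteq\dots$ be finite-dimensional with union dense in $Y$. Each $Y_j$ embeds with distortion less than $K+1/j$ into some $E_l[\ell_2]$, hence into $E_l[\ell_2]$ for all $l\ge l_j$, where we may take $l_1<l_2<\dots$. For $l_j\le l<l_{j+1}$ let $T_l$ be such an embedding of norm one. Then $y\mapsto(T_ly)_\UU$ extends from $\bigcup_jY_j$ to the required embedding.
\end{proof}

Next we introduce a sum operation on $\Amb$. An operator $a$ on $\ell_2$ acts on the last tensor factor, and so it induces operators $\hat a$ on $\Amb$ and on each $Z_k$, of norm at most $\|a\|$. The map $a\mapsto\hat a$ is a unital homomorphism, and the action on $\Amb$ is the restriction of the action of $I\otimes\hat a$ on $E_k[Z_k]$. Fix isometries $v_0,v_1,\dots$ of $\ell_2$ with mutually orthogonal ranges, and put
\[
x_0\boxplus\dots\boxplus x_n=\sum_{i=0}^n\hat v_ix_i,\qquad x_i\in\Amb.
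\]
If $(v_i')$ is another such family, then $\sum_{i\le n}v_i'v_i^*$ is a contraction. Hence the norm of the sum does not depend on the family. In particular, it is unchanged when the terms are permuted or regrouped. Similarly, it does not increase when terms are deleted, and so it is at least $\max_i\|x_i\|$. For subspaces $W_i\subseteq\Amb$, we denote by $W_0\boxplus W_1\boxplus\cdots$ the closed span of the spaces $\hat v_i(W_i)$. By Lemma~\ref{lem:near}(b),
\begin{equation}\label{eq:add}
\|\Gamma_k(x\boxplus y)-\Gamma_k(x)-\Gamma_k(y)\|_\infty\le\eta_k\|x\boxplus y\|^2.
\end{equation}

\begin{definition}
Let $W\subseteq\Amb$. A linear map $\Phi\colon W\to\Amb$ is an \emph{$\varepsilon$-congruence} if
\[
e^{-\varepsilon}\|x\boxplus y\|\le\|\Phi x\boxplus y\|\le e^\varepsilon\|x\boxplus y\|,\qquad x\in W,\ y\in\Amb.
\]
\end{definition}

By \eqref{eq:add} and Lemma~\ref{lem:near}(a), a linear map $\Phi$ is a $\frac1k$-congruence provided that
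\begin{equation}\label{eq:criterion}
\|\Gamma_k(\Phi x)-\Gamma_k(x)\|_\infty\le48\eta_k\max\{\|x\|,\|\Phi x\|\}^2,\qquad x\in W.
\end{equation}

\subsection{Absorption}
Every separable subspace of $\Amb$ is absorbed by a sum of finite-dimensional ones.

\begin{proposition}\label{prop:absorb}
For every separable $W\subseteq\Amb$ there are finite-dimensional spaces $G_n\subseteq W$ such that $Y=G_1\boxplus G_2\boxplus\cdots$ satisfies $W\oplus Y\simeq Y$.
\end{proposition}
\begin{proof}
Let $F\subseteq W$ be finite-dimensional and $k\ge\dim F$. Take $C,S$ from Lemma~\ref{lem:near}(e), applied in $E_k[Z_k]$, and let $G$ be the sum of the ranges of $I-C$ and $S$. The formula
\[
\Phi(w\boxplus g)=(Cw-Sg)\boxplus(Sw+Cg)
\]
defines an operator on $W\boxplus G$. By \eqref{eq:add} and Lemma~\ref{lem:near}(e), it satisfies \eqref{eq:criterion} with $3$ in place of $48$. So $\Phi$ is a $\frac1k$-congruence. It is surjective, being an injective finite rank perturbation of the identity.

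Let $(w_j)$ be dense in $W$. We use this construction repeatedly to obtain spaces $G_n$ and surjective $2^{-n}$-congruences $\Phi_n$ on $W\boxplus G_n$. We let $\Phi_n$ act on longer sums $W\boxplus G_1\boxplus G_2\boxplus\cdots$ by leaving the other coordinates fixed, and we put $\Theta_n=\Phi_n\cdots\Phi_1$. In the first step we take $F=\{0\}$. In step $n+1$ we take for $F$ the space of $W$-coordinates of the vectors from $\Theta_n(A_n)$, where
\[
A_n=\Span\{w_1,\dots,w_n\}\boxplus G_1\boxplus\dots\boxplus G_n.
\]

Each $\Theta_n$ is an automorphism of $\widetilde Y=W\boxplus G_1\boxplus G_2\boxplus\cdots$ with $\|\Theta_n\|,\|\Theta_n^{-1}\|\le e$. We identify $Y$ with the subspace of $\widetilde Y$ on which the $W$-coordinate vanishes, so $\widetilde Y\simeq W\oplus Y$.

Let $x\in A_j$, and let $z_n$ be the $W$-coordinate of $\Theta_nx$. For $n\ge j$, the $G_{n+1}$-coordinate of $\Theta_nx$ is zero, and $z_n$ belongs to the space $F$ used in step $n+1$. Hence
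\[
\|z_{n+1}\|\le\tfrac12\|z_n\|,\qquad\|\Theta_{n+1}x-\Theta_nx\|\le3\|z_n\|.
\]
So $\Theta_nx$ converges to an element of $Y$. As $\bigcup_jA_j$ is dense, the operators $\Theta_n$ converge pointwise to an isomorphic embedding $\Theta\colon\widetilde Y\to Y$. If $y\in Y$ is supported on $G_1,\dots,G_n$, then it is fixed by $\Phi_i$ for all $i>n$, and so $y=\Theta(\Theta_n^{-1}y)$. Thus $\Theta$ is onto.
\end{proof}

\subsection{Full subspaces}
Call a subspace $W\subseteq\Amb$ \emph{full} if the spaces $E_k$ embed into $W$ with uniformly bounded distortion. A full space is infinite-dimensional. A subspace $W'$ of finite codimension in a full space $W$ is full, because $W$ embeds isomorphically into $W'_\UU$. The next lemma is where the rigidity of the spaces $E_k$ is used.

\begin{lemma}\label{lem:split}
Let $W\subseteq\Amb$ be full, $F\subseteq\Amb$ finite-dimensional and $\varepsilon>0$. There are a subspace $W'\subseteq W$ of finite codimension and an operator $J\colon F\to W$ such that $f\boxplus w\mapsto Jf+w$ is an $\varepsilon$-congruence of $F\boxplus W'$ onto $W$. In particular, $\Amb$ is $1$-representable in $W$.
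\end{lemma}
\begin{proof}
Take $k\ge\max\{\dim F,1/\varepsilon\}$ so large that there is $T\colon E_{k+1}\to W$ with $\|x\|/k\le\|Tx\|\le\|x\|$ for all $x$. Write $\eta=\eta_k$. By \eqref{eq:chain}, the range of $T$ lies in $E_{k+1}\otimes Z'$ for some $Z'\subseteq Z_{k+1}$ of dimension at most $(\dim E_{k+1})^2\le m_{k+1}$. Let $a,b$ be given by Lemma~\ref{lem:near}(c), so $\|a\|,\|b\|\le2$. Apply Proposition~\ref{prop:rigid}(b) to $\frac12(I\otimes b)T$, and compose with $2(I\otimes a)$. We obtain a unit vector $r\in R_k$ and $z\in Z_{k+1}$ such that
\[
\|T(g\otimes r)-g\otimes r\otimes z\|\le\frac{\eta}{2k}\|g\|,\qquad g\in F_k.
\]
The lower bound on $T$ gives $\|z\|\ge1/(2k)$. Put $\rho=r\otimes z/\|z\|$, which is a unit vector of $R_k[Z_{k+1}]$, and $T_0g=T(g\otimes r)/\|z\|$. Then $T_0$ maps $F_k$ into $W$ and
\begin{equation}\label{eq:close}
\|T_0g-g\otimes\rho\|\le\eta\|g\|,\qquad g\in F_k.
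\end{equation}

Let $u\colon F\to G$, with $G\in\GG_k$, be given by Lemma~\ref{lem:near}(d), and regard $G$ as a summand of $F_k$. Let $\rho^*$ be a norming functional of $\rho$. Define a contractive projection $\pi$ on $Z_k=\ell_2^{d_k}[R_k[Z_{k+1}]]$ by applying $y\mapsto\rho^*(y)\rho$ to the coordinates in the block of $G$ and annihilating the other coordinates. By \eqref{eq:chain}, the contraction $P=I\otimes\pi$ maps $\Amb$ into $G\otimes\rho$. It is the identity on $G\otimes\rho$, so \eqref{eq:close} implies that $PT_0$ is a bijection of $G$ onto $G\otimes\rho$. Hence
\[
W=T_0(G)\oplus W',\qquad\text{where }W'=W\cap\ker P.
\]
With $J=T_0u$, the map $\Phi(f\boxplus w)=Jf+w$ is thus a bijection of $F\boxplus W'$ onto $W$.

It remains to check \eqref{eq:criterion}. Let $x=f\boxplus w$ have norm one, and put $y=uf\otimes\rho+w\in E_k[Z_k]$. Then $\|y\|\le3$, $\|\Phi x-y\|\le2\eta$, $Py=uf\otimes\rho$ and $\Gamma_k(uf\otimes\rho)=\Gamma_k(uf)$. Consider the functions
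\[
\Gamma_k(\Phi x),\quad\Gamma_k(y),\quad\Gamma_k(uf)+\Gamma_k(w),\quad\Gamma_k(f)+\Gamma_k(w),\quad\Gamma_k(x).
\]
By \eqref{eq:lip}, Lemma~\ref{lem:near}(b), Lemma~\ref{lem:near}(d) and \eqref{eq:add}, respectively, the distances between consecutive ones are at most $14\eta$, $9\eta$, $\eta$ and $\eta$. So \eqref{eq:criterion} holds.
\end{proof}

\begin{proposition}\label{prop:complemented}
Let $W\subseteq\Amb$ be full and let $G_n\subseteq\Amb$ be finite-dimensional. Then $Y=G_1\boxplus G_2\boxplus\cdots$ is isomorphic to a complemented subspace of $W$.
\end{proposition}
\begin{proof}
Put $W_0=W$. Lemma~\ref{lem:split} gives full spaces $W_n\subseteq W_{n-1}$ and operators $J_n$ such that $g\boxplus w\mapsto J_ng+w$ is a $2^{-n}$-congruence of $G_n\boxplus W_n$ onto $W_{n-1}$. By induction,
\[
g_1\boxplus\dots\boxplus g_n\boxplus w\mapsto J_1g_1+\dots+J_ng_n+w
\]
is a bijection of $G_1\boxplus\dots\boxplus G_n\boxplus W_n$ onto $W$ which changes norms by a factor of at most $e$. Hence the closed span $Y'$ of the spaces $J_n(G_n)$ is isomorphic to $Y$. Moreover, the projection $Q_n$ of $W$ onto $\sum_{i\le n}J_i(G_i)$ along $W_n$ has norm at most $e^2$. As $W$ is reflexive, the weak limits $Qw=\lim_\UU Q_nw$ exist, and they define a bounded projection onto $Y'$.
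\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $W\subseteq\Amb$ be separable and let $W'\subseteq\Amb$ be full. Take $Y$ from Proposition~\ref{prop:absorb}. By Proposition~\ref{prop:complemented}, $W'\simeq Y\oplus W''$ for some $W''$, and so
\begin{equation}\label{eq:decomposition}
W'\simeq Y\oplus W''\simeq W\oplus Y\oplus W''\simeq W\oplus W'.
\end{equation}
By symmetry, any two separable full subspaces of $\Amb$ are isomorphic.

Using Lemma~\ref{lem:universal}, let $X\subseteq\Amb$ be a separable space containing isometric copies of all $E_k$. It is full and superreflexive. It is not isomorphic to $\ell_2$, since the distances of the $E_k$ to Euclidean spaces are unbounded.

Suppose that a separable space $X'$ is $K$-representable in $X$, and that $X$ is crudely finitely representable in $X'$. By Lemma~\ref{lem:universal}, $d_{BM}(X',W)\le K$ for some $W\subseteq\Amb$, and this $W$ is full. Hence $X'\simeq W\simeq X$, so $X$ is determined by its finite-dimensional subspaces. Moreover, $X$ is $1$-representable in $W$ by Lemma~\ref{lem:split}, and so it is $K$-representable in $X'$. In the notation of Lemma~\ref{lem:LM}, we have proved that
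\[
\isomrf{X}=\Big(\bigcup_{K\in\Nat}L_K\Big)\cap\bigcap_{K\in\Nat}\big((\PP_\infty\setminus L_K)\cup M_K\big).
\]
This is the intersection of an $F_\sigma$-set and a $G_\delta$-set. It is $\Dtwo$-hard by Theorem~\ref{thm:isomorphism}.
\end{proof}

\section{Open questions and remarks}

Let $X$ be the space from Theorem~\ref{thm:example}. By Lemma~\ref{lem:universal} and \eqref{eq:decomposition}, we have $X\oplus Y\simeq X$ for every separable $Y$ which is crudely finitely representable in $X$. In particular, $X$ shares with the example of \cite{JS12} the property that each of its subspaces is isomorphic to a complemented one.

The proof of Lemma~\ref{lem:scalar} relies on $q<2$ and on the presence of two bases in general position. We do not know whether these features can be avoided.

\begin{question}
Can a separable infinite-dimensional space which is determined by its finite-dimensional subspaces, and is not isomorphic to $\ell_2$, have type $2$? Can it have an unconditional basis?
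\end{question}

Theorem~\ref{thm:B} locates the simplest non-Hilbertian isomorphism classes at the second level of the difference hierarchy over the $F_\sigma$-sets. It says nothing about the higher levels.

\begin{question}
Is there an isomorphism class which is both $F_{\sigma\delta}$ and $G_{\delta\sigma}$ but does not belong to $\Dtwo$?
\end{question}

Finally, our results do not decide the second part of \cite[Question 2]{CDDK2}, which asks whether the isomorphism class of the Gurari\u{\i} space is Borel.

\end{document}
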